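\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{define}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\OM}{\Omega_X^M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\got}{\mathfrak g}
\newcommand{\La}{\Lambda}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\fin}{\quad$\blacksquare$\medskip}

\begin{document}

\noindent{\Large\bf NON-EQUILIBRIUM STOCHASTIC DYNAMICS\\[1mm]
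WITH SINGULAR INTERACTION\\[2mm]
ON MARKED CONFIGURATION SPACES}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\bf Abstract\end{center}

\noindent{\small We construct the dynamics of infinitely many Brownian particles in $\R^3$ with Lennard-Jones interaction, for all times and for every initial configuration in an explicit set. This set consists of the configurations whose nearest neighbour distances decay at infinity more slowly than any power. The process stays in this set, is unique in law, is strong Markov, and is the limit of the finite systems. There is no restriction on density or temperature, and no invariant measure is used. More generally, we allow repulsive cores of order $r^{-s}$ with $s>6$, marks in a compact homogeneous space, and regular forces which need not be gradients. If the interaction decays exponentially, the solution is strong and pathwise unique. The main step is a local energy bound which is uniform in the number of particles. It rests on compensated integrability for the network of forces, on the buckling of force chains under noise, and on a local form of the second law of thermodynamics.}

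\setcounter{section}{-1}
\section{Introduction}

Albeverio, Kondratiev, Lytvynov and Us \cite{AKLU}, extending \cite{AKR1}, developed a differential geometry on the space $\OM$ of configurations in $X$ with marks in a homogeneous space $M$. Their guiding example is a gas of particles in $X=\R^3$ with spins in $M=S^2$. The diffusion attached to this geometry describes free particles, and they point to the interacting case as the next step. Without marks, the interacting diffusion should solve
\begin{equation}\label{intro}
dx_i=-\sum_{j\ne i}\nabla\Phi(x_i-x_j)\,dt+\sqrt2\,dB_i,\qquad i=1,2,\dots
\end{equation}
The basic example is the Lennard-Jones potential $\Phi(x)=c_1|x|^{-12}-c_2|x|^{-6}$.

In equilibrium, \eqref{intro} is well understood. Lang \cite{Lang} solved it for smooth $\Phi$. Singular potentials were treated with Dirichlet forms in \cite{Osada,Yoshida,AKR2}. Finite volume approximations and uniqueness were studied in \cite{GKR,OT,KOT}, and very general reference measures are now covered \cite{OO,SOsada}. These results hold for almost every, or quasi-every, initial configuration with respect to an equilibrium measure. They do not say whether the system can be started from a given configuration, such as the lattice $\Z^3$, or a dense half-space next to a dilute one.

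The reference result on this non-equilibrium problem is due to Fritz \cite{Fritz}; see also \cite{FRZ}. He solved \eqref{intro} on an explicit set of configurations for smooth superstable potentials of finite range in dimension $d\le4$. He could allow singular potentials only without noise and for $d\le2$. For logarithmic interaction on the line, explicit initial data are treated in \cite{KT,Tsai,AL}, using the order of the particles or a determinantal structure. To our knowledge, the problem has remained open for singular potentials in $\R^3$.

In the present paper we solve it for a class which contains the Lennard-Jones potential. Let $a_i$ be the distance from $x_i$ to its nearest neighbour. Let $\Omega_*$ be the set of marked configurations with $\inf_i(1+|x_i|)^\alpha a_i>0$ for every $\alpha>0$. Our main result, Theorem~\ref{main}, says that the equations of motion are globally well posed in $\Omega_*$ and define a diffusion there. It applies also to fluids of interacting spins and to self-propelled particles, whose drift is not a gradient. Stationary solutions with finite local moments are mixtures of ours (Corollary~\ref{equil}).

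As in \cite{FD,Fritz}, one has to bound the energy in a ball of radius $R$ in terms of the energy in larger balls. Let $e_i=a_i^{-s}$ be the size of the energy of particle $i$ for a core $r^{-s}$. Two terms in the energy balance are superlinear in the energy. The flux through the boundary involves $R^{-2}\sum e_i^2$, and a priori a single $e_i$ may be as large as $R^3$. The It\^o correction has size $\sum e_i^{1+2/s}$. It cannot be absorbed pointwise by the dissipation, which vanishes in a compressed crystal. We overcome this in three steps.

First, a compressed particle is either braced by its neighbours in all directions or is linearly unstable. The forces on braced particles satisfy an $\ell^{3/2}$ bound. This is a discrete version of Serre's compensated integrability \cite{Serre1,Serre2}, and like Serre we prove it by optimal transport.

Second, the unstable particles, for example those in a straight compressed chain, buckle under the noise. We show that many unstable modes can be held in place only by forcing a comparable number of coordinates. The counting argument is in the spirit of the data rate theorems of control theory \cite{NE}. Together with the first step it gives higher integrability of the energy, and this controls the flux.

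Third, we show that the heat absorbed from the noise in a ball is essentially at most $\log R$ per particle. This is a localized version of the fluctuation relation \cite{LS,Seifert}, and it takes the place of the local entropy estimates of \cite{HS}. It controls the It\^o correction.

Uniqueness then follows from Lanford's iteration \cite{Lanford}, after the tail of the potential has been removed by a Girsanov transformation.

Finally, we note two limitations. We treat dimension three only. For tails with power decay, such as the Lennard-Jones tail, we prove uniqueness in law but not pathwise uniqueness.

\section{Interacting particles with marks}

\subsection{Tempered configurations}

Let $X=\R^3$. We write $\la x\ra:=1+|x|$, and $\La_R(z)$ for the open ball with centre $z$ and radius $R$. Put $\La_R:=\La_R(0)$.

Let $G$ be a compact group of orthogonal matrices and let $M$ be one of its orbits. Every homogeneous space of a compact Lie group has this form. The Lie algebra $\got$ of $G$ consists of skew-symmetric matrices, and we fix a scalar product on it.

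The marked configuration space $\OM$ consists of the finite or countable sets $\om=\{(x_i,m_i)\}\subset X\times M$ whose positions $x_i$ are distinct and have no accumulation point. It carries the vague topology. We put
\[
r_{ij}:=|x_i-x_j|,\qquad a_i:=\min\Big(1,\min_{j\ne i}r_{ij}\Big),\qquad
\|\om\|_\alpha:=\sup_i\,\la x_i\ra^{-\alpha}a_i^{-1}.
\]

\begin{define}\rm The set of tempered configurations is
\[
\Omega_*:=\big\{\,\om\in\OM\mid\|\om\|_\alpha<\infty\text{ for all }\alpha>0\,\big\}.
\]
A subset of $\Omega_*$ is called bounded if each $\|\cdot\|_\alpha$ is bounded on it.
\end{define}

\subsection{The equations of motion}

The interaction consists of a repulsive core $\phi$ and a regular part $U^1$, $U^2$. The regular part takes values in $\R^3\oplus\got$, which is the one-particle tangent space of \cite{AKLU}. We assume the following.

\begin{description}
\item[{\rm(H1)}] The function $\phi\in C^\infty((0,\infty))$ is nonincreasing and vanishes on $[1,\infty)$. There are $s>6$, $r_0\in(0,1)$ and $c,C>0$ such that $|\phi^{(k)}(r)|\le Cr^{-s-k}$ for $0\le k\le3$, and $-\phi'(r)\ge cr^{-s-1}$ for $r\le r_0$.
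\item[{\rm(H2)}] The function $U^1$ on $X\times M$ is bounded and Lipschitz. The function $U^2$ on $(X\times M)^2$ is locally Lipschitz. For some $\gamma>9/2$, both $|U^2|$ and the local Lipschitz constant of $U^2$ at $(x,m;x',m')$ are at most $C\la x-x'\ra^{-\gamma}$.
\end{description}
We write $\phi(x)$ for $\phi(|x|)$, and set
\begin{gather*}
k_{ij}:=-\frac{\phi'(r_{ij})}{r_{ij}}\ge0,\qquad F_i:=\sum_{j\ne i}k_{ij}(x_i-x_j),\\
U_i=(u_i,\vartheta_i):=U^1(x_i,m_i)+\sum_{j\ne i}U^2(x_i,m_i;x_j,m_j)\in\R^3\oplus\got.
\end{gather*}
The equations of motion are
\begin{equation}\label{sde}
dx_i=(F_i+u_i)\,dt+\sqrt2\,dB_i,\qquad dm_i=\big(\vartheta_i\,dt+\sqrt2\circ dW_i\big)m_i.
\end{equation}
Here $B_i$ and $W_i$ are independent standard Brownian motions in $\R^3$ and $\got$, and $\circ$ is the Stratonovich differential.

\begin{define}\rm A solution is a family of continuous adapted processes $(x_i,m_i)$, on some filtered probability space carrying the Brownian motions, such that $\om(t):=\{(x_i(t),m_i(t))\}\in\OM$ and \eqref{sde} holds for all $t\ge0$. It is tempered if almost surely $\sup_{t\le T}\|\om(t)\|_\alpha<\infty$ for all $T,\alpha>0$.
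\end{define}

\begin{exa}\label{LJ}\rm Let $\Phi(r)=c_1r^{-12}-c_2r^{-6}$ with $c_1>0$; the temperature is absorbed in $c_1$ and $c_2$. Take a smooth nonincreasing cutoff $\zeta$ which equals $1$ near $0$ and is supported in a subinterval of $[0,1)$ on which $\Phi>0$ and $\Phi'<0$. Put $\phi=\zeta\Phi$ and $U^1=0$, and let $U^2$ be the force of the potential $(1-\zeta)\Phi$. Then (H1) and (H2) hold with $s=12$ and $\gamma=7$. If $M$ is a point, \eqref{sde} is \eqref{intro}.
\end{exa}

\begin{exa}\rm Let $M=S^2$ and $G=SO(3)$. Add to Example~\ref{LJ} the force and torque of the pair energy $-J(x-x')\,m\cdot m'$, where $J$ and its first two derivatives are $O(\la x\ra^{-5})$. This is the Heisenberg ferrofluid. The choice $U^1(x,m)=(v_0m,0)$ gives instead active Brownian particles with speed $v_0$.
\end{exa}

For a finite configuration we put $H:=\sum_{i<j}\phi(r_{ij})$, so that $F_i=-\nabla_iH$.

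\begin{lem}\label{finite} For a finite initial configuration, \eqref{sde} has a pathwise unique global strong solution.
\end{lem}

\pf The coefficients are bounded and Lipschitz as long as $H$ stays bounded. Let $r$ be the smallest distance between two particles. Sum the $F_k$ over one side of a plane which separates these two particles and is perpendicular to the line joining them. Since all forces are repulsive, this gives $\sum_k|F_k|\ge|\phi'(r)|$. The drift of $H$ is at most $Cr^{-s-2}-\frac12\sum_k|F_k|^2+C$, with $C$ depending on the number of particles. It is therefore bounded above, and $H$ does not explode.\fin

\subsection{The main theorem}

\begin{thm}\label{main} Suppose that {\rm(H1)} and {\rm(H2)} hold.

{\rm(i)} For every $\om\in\Omega_*$ there is a tempered solution of \eqref{sde} with $\om(0)=\om$. It is unique in law.

{\rm(ii)} The laws $P_\om$ of $\om(\cdot)$ on $C([0,\infty);\OM)$ form a strong Markov family on $\Omega_*$. If $\om_n\to\om$ vaguely within a bounded subset of $\Omega_*$, then $P_{\om_n}\to P_\om$ weakly. In particular, $P_\om$ is the limit of the laws of the finite systems started from $\om\cap(\La_n\times M)$.

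{\rm(iii)} If in addition $|U^2|\le Ce^{-c|x-x'|}$ for some $c>0$, then the tempered solution is strong and pathwise unique.

{\rm(iv)} There is $\kappa_0=\kappa_0(s)>0$ with the following property. If $\inf_ia_i(0)>0$ and $T>0$, then for some $C$ and all $z\in\R^3$, $\delta>0$,
\[
P_\om\big(\text{$x_i(t)\in\La_1(z)$ and $a_i(t)<\delta$ for some $i$ and some $t\le T$}\big)\le C\exp(-\delta^{-\kappa_0}).
\]
\end{thm}

Sections 2--4 deal with finite systems. The theorem is proved in Section~5.

\section{The geometry of repulsive forces}

In this section we fix a finite configuration. Constants do not depend on it. For $\La\subset\R^3$, the symbol $\sum_\La$ denotes the sum over all $i$ with $x_i\in\La$.

\subsection{Packing estimates}

\begin{lem}\label{pack} Let $p>3$, $q\ge1$, and let $I$ be any set of particles.

{\rm(a)} Suppose that $a_j\ge\rho$ for $j\in I$. Then a ball of radius $r$ contains at most $(1+2r/\rho)^3$ particles of $I$, and $\sum_{j\in I\setminus\{i\}}r_{ij}^{-p}\le C\rho^{-p}$ for every particle $i$.

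{\rm(b)} $\sum_{i\in I}\big(\sum_{j\in I\setminus\{i\}}r_{ij}^{-p}\big)^q\le C\sum_{i\in I}a_i^{-pq}$.

{\rm(c)} If $I$ lies in a cube of side $\ell\ge1$, then $|I|^{1+q}\le C\ell^{3q}\sum_{i\in I}a_i^{-3q}$.

{\rm(d)} $\sum_{i\in I}\big(\sum_{j\in I}\la r_{ij}\ra^{-p}\big)^q\le C\sum_{i\in I}a_i^{-3q}$.

{\rm(e)} $\sum_{j:\,0<r_{ij}\le1}(a_j/r_{ij})^3\le C\log(3/a_i)$ for every $i$.
\end{lem}

\pf The balls $\La_{a_j/2}(x_j)$ are disjoint. For $j\ne i$ and $y$ in the $j$-th ball we have $r_{ij}/2\le|y-x_i|\le3r_{ij}/2$. Hence, for $p\ge3$,
\begin{equation}\label{compare}
a_j^3r_{ij}^{-p}\le C\int_{\La_{a_j/2}(x_j)}|y-x_i|^{-p}\,dy.
\end{equation}
Since $r_{ij}\ge\max(a_i,a_j)$, this gives (a) and (e).

In (b), the $j$ with $a_j\ge a_i$ contribute at most $Ca_i^{-p}$ to the inner sum, by (a). The others contribute $\sum_jK_{ij}a_j^{-p}$, where $K_{ij}:=(a_j/r_{ij})^p\one_{\{a_j<a_i\}}$. The column sums of $K$ are bounded by (a). The row sums are at most $a_i^{p-3}\sum_{j\ne i}a_j^3r_{ij}^{-p}\le C$, by \eqref{compare}. Thus $K$ is bounded on $\ell^q$, and (b) follows.

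Part (c) follows from $\sum_{i\in I}a_i^3\le C\ell^3$ and H\"older's inequality.

For (d), let $n_y$ be the number of particles of $I$ in the unit cube at $y\in\Z^3$. By the inequalities of H\"older and Young, the left side is at most $C\sum_yn_y^{1+q}$. Now apply (c).\fin

\subsection{Compensated integrability}

The support which particle $i$ receives in its weakest direction is
\[
g_i:=\min_{|\theta|=1}\sum_{j\ne i}k_{ij}\,|\theta\cdot(x_i-x_j)|.
\]
The next lemma is closely related to Serre's estimate for tensors supported by a graph \cite[Theorem~4.1]{Serre2}. Here the forces need not balance at the vertices which are counted.

\begin{lem}\label{serre} For arbitrary symmetric weights $k_{ij}\ge0$, the quantities $F_i$ and $g_i$ satisfy
\[
\Big(\sum_ig_i^{3/2}\Big)^{2/3}\le2\sum_i|F_i|.
\]
\end{lem}

\pf Take $t_i>0$ with $\sum t_i=1$. By the existence theorem for semi-discrete optimal transport \cite{AHA}, there are numbers $h_i$ such that the convex sets
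\[
C_i:=\big\{\,p\in\overline\La_1\mid p\cdot x_i-h_i\ge p\cdot x_j-h_j\text{ for all }j\,\big\}
\]
have volumes $t_i|\La_1|$. Let $p_i\pm v_i$ be the endpoints of a diameter of $C_i$. Then $|v_i|\ge t_i^{1/3}/2$. We have $(p-p')\cdot(x_i-x_j)\ge0$ for $p\in C_i$ and $p'\in C_j$. Choosing the signs, we get
\[
(p_i-p_j)\cdot(x_i-x_j)\ge|v_i\cdot(x_i-x_j)|+|v_j\cdot(x_i-x_j)|.
\]
Therefore
\[
\sum_i|F_i|\ge\sum_iF_i\cdot p_i=\sum_{i<j}k_{ij}(p_i-p_j)\cdot(x_i-x_j)\ge\sum_i|v_i|g_i\ge\frac12\sum_it_i^{1/3}g_i.
\]
It remains to take the supremum over $(t_i)$.\fin

\begin{prop}\label{local} Let $1\le\ell\le R/20$, and put $\mathsf E:=\sum_{\La_{6R}}a_i^{-s}$ and $\mathsf D:=\sum_{\La_{6R}}|F_i|^2$. Then
\[
\Big(\sum_{\La_{5R}}g_i^{3/2}\Big)^{4/3}\le C\big(\ell^2\,\mathsf E^{1/3}\mathsf D+\ell^{-2}\mathsf E^2\big).
\]
\end{prop}

\pf Let $Q$ be a cube of a grid of mesh $\ell$ which meets $\La_{5R}$. Let $\mathsf N_Q$, $\mathsf E_Q$, $\mathsf D_Q$ be the sums of $1$, $a_i^{-s}$, $|F_i|^2$ over the concentric cube $7Q\subset\La_{6R}$. Take $0\le\chi\le1$ equal to $1$ on $3Q$, supported in $5Q$, and with Lipschitz constant $1/\ell$. Put $\chi_i:=\chi(x_i)$.

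Apply Lemma~\ref{serre} to the weights $\chi_i\chi_jk_{ij}$. For $x_i\in Q$ the value of $g_i$ is unchanged, while $F_i$ becomes
\[
\chi_i^2F_i+\chi_i\sum_jk_{ij}(\chi_j-\chi_i)(x_i-x_j).
\]
By Lemma~\ref{pack}(b), we obtain $(\sum_Qg_i^{3/2})^{2/3}\le2(\mathsf N_Q\mathsf D_Q)^{1/2}+C\mathsf E_Q/\ell$. By Lemma~\ref{pack}(c) and $s>6$, we have $\mathsf N_Q^3\le C\ell^6\mathsf E_Q$. Hence
\[
\sum_Qg_i^{3/2}\le C\big(\ell^{3/2}\,\mathsf E_Q^{1/4}\mathsf D_Q^{3/4}+\ell^{-3/2}\mathsf E_Q^{3/2}\big).
\]
The cubes $7Q$ have bounded overlap. We sum over the grid and use H\"older's inequality.\fin

\subsection{Braced and unstable particles}

Let $A_{ij}:=\nabla_i\nabla_jH$ be the $3\times3$ blocks of the Hessian of $H$. Let $c_0>0$ be a small constant depending only on $\phi$.

\begin{define}\rm Particle $i$ is braced if $g_i\ge c_0a_i^{-s-1}$. It is unstable if $\theta\cdot A_{ii}\theta\le-c_0a_i^{-s-2}$ for some unit vector $\theta$.
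\end{define}

\begin{lem}\label{dich} {\rm(a)} Suppose that $a_i\le r_0$ and that at most $c_0a_i^{-s-2}$ particles lie within distance $1$ of $x_i$. Then $i$ is braced or unstable.

{\rm(b)} Suppose that a set $J$ contains $\nu$ unstable particles with $a/2\le a_i<a$. Then the matrix $(A_{ij})_{i,j\in J}$ has at least $c\nu$ eigenvalues which are at most $-ca^{-s-2}$.
\end{lem}

\pf (a) Let $\theta$ attain the minimum in $g_i$. Then
\[
\theta\cdot A_{ii}\theta=\sum_{j\ne i}\big(\phi''(r_{ij})+k_{ij}\big)\frac{(\theta\cdot(x_i-x_j))^2}{r_{ij}^2}-\sum_{j\ne i}k_{ij}.
\]
For $r_{ij}\le r_0$ we have $|\phi''(r_{ij})|\le Ck_{ij}$, so these $j$ contribute at most $Cg_i/a_i$ to the first sum. The others contribute at most $Cc_0a_i^{-s-2}$. The last sum is at least $ca_i^{-s-2}$. If $i$ is not braced and $c_0$ is small, then $i$ is unstable.

(b) Let $\theta_i$ be an unstable direction for each of the $\nu$ particles. For $K\ge1$, Lemma~\ref{pack}(a) lets us select at least $c\nu/K^3$ of them at mutual distances at least $Ka$. On this selection, the matrix $(\theta_i\cdot A_{ij}\theta_j)$ has diagonal entries at most $-c_0a^{-s-2}$. Its absolute off-diagonal row sums are at most $C(Ka)^{-s-2}$. Fix $K$ large and use the min-max principle.\fin

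\section{Escape from unstable equilibria}

The following lemma bounds from below the forcing needed to hold a noisy linear system near an unstable equilibrium. Each particle contributes at most $1$ to the first sum in \eqref{cost}, however strongly it is forced. The forcing may depend on the whole Brownian path.

\begin{lem}\label{gauss} There are absolute constants $c>0$ and $L_0$ with the following property. Let $L\ge L_0$, $|J|\le L$ and $f\in(\R^3)^J$. Let $A$ be a symmetric matrix on $(\R^3)^J$ with $\|A\|\le L$, and suppose that at least $n\ge1$ of its eigenvalues are at most $-\lambda$. Let $0<\tau\le1$ and $\lambda\tau\ge\log^2L$. Let $B$ be a standard Brownian motion in $(\R^3)^J$ on $[0,\tau]$.

Then there is an event of probability at least $1/2$, depending measurably on the data, on which the following holds. Whenever
\[
z(t)=\int_0^t(f-Az+v+\hat v)\,dt'+\sqrt2\,B(t),\qquad t\le\tau,
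\]
with $|v|,|\hat v|\le L$ and $|z(\tau)|\le L$, we have
\begin{equation}\label{cost}
\sum_{j\in J}\min\Big(1,\int_0^\tau|v_j|^2dt\Big)+\lambda^{-2}\int_0^\tau|A\hat v|^2dt\ \ge\ \frac{cn}{\log^2L}.
\end{equation}
\end{lem}

\pf Divide $[\lambda,L]$ into dyadic intervals. We find $\lambda'\ge\lambda$ and $n'\ge\max(1,n/(2\log L))$ orthonormal vectors $e_l$ with $Ae_l=-\lambda_le_l$ and $\lambda_l\in[\lambda',2\lambda']$. Define $\mathcal T\colon L^2([0,\tau];(\R^3)^J)\to\R^{n'}$ by
\[
(\mathcal Tv)_l:=\beta_l\int_0^\tau e^{-\lambda_lt}\,e_l\cdot v(t)\,dt,\qquad\beta_l:=\Big(\int_0^\tau e^{-2\lambda_lt}dt\Big)^{-1/2}\le L.
\]
This map is a contraction, and $|\mathcal T\hat v|\le\lambda^{-1}\|A\hat v\|_{L^2}$. The variables $\xi_l:=\beta_l\int_0^\tau e^{-\lambda_lt}e_l\cdot dB$ are independent standard Gaussians. Integrating $d(e^{-\lambda_lt}e_l\cdot z)$, we get
\begin{equation}\label{duh}
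\big|\sqrt2\,\xi+\mathcal Tf+\mathcal Tv+\mathcal T\hat v\big|\le L^2e^{-\lambda\tau}\le1/L.
\end{equation}

Next, forcing a few particles reaches only a subspace of small dimension. Indeed,
\[
e^{-\lambda_lt}=\sum_{p\ge0}(2\lambda'-\lambda_l)^p\,\frac{t^pe^{-2\lambda't}}{p!},
\]
and the $p$-th term lies in $[0,2^{-p}]$. Let $P:=\lceil5\log L\rceil$. For $J'\subset J$, let $V_{J'}\subset\R^{n'}$ be spanned by the vectors $\big(\beta_l(2\lambda'-\lambda_l)^p\,e_l\cdot y\big)_l$, where $p<P$ and $y\in(\R^3)^J$ is supported in $J'$. Then $\dim V_{J'}\le3P|J'|$. If $v$ is supported in $J'$ and $|v|\le L$, then $\mathcal Tv$ is within distance $2^{1-P}L^2\le1/L$ of $V_{J'}$.

Let $\delta>0$ be a small absolute constant and $k:=\delta n'/\log L$. Suppose that the left side of \eqref{cost} is less than $k$. Put $J':=\{j\mid\int|v_j|^2>1\}$. Then $|J'|\le k$, and both $\|v\one_{J\setminus J'}\|_{L^2}$ and $|\mathcal T\hat v|$ are at most $\sqrt k$. By \eqref{duh}, for large $L$,
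\begin{equation}\label{near}
\operatorname{dist}\big(\sqrt2\,\xi+\mathcal Tf,\,V_{J'}\big)\le2\sqrt k+2/L\le3\sqrt{\delta n'}.
\end{equation}
For a fixed $J'$ with $|J'|\le k$, the space $V_{J'}$ has codimension $n''\ge n'/2$. A standard Gaussian measure on $\R^{n''}$ gives mass at most $(e\varrho^2/n'')^{n''/2}$ to any ball of radius $\varrho$. So \eqref{near} has probability at most $(18e\delta)^{n'/4}$. There are at most $(L+1)^k\le e^{2\delta n'}$ such sets $J'$. For small $\delta$, the event that \eqref{near} fails for all of them has probability at least $1/2$. A measurable choice of the eigenvectors gives the required measurability.\fin

\section{The local energy bound}

\subsection{Induction over scales}

In this section we consider any finite system of non-colliding particles with deterministic initial positions which satisfies
\begin{equation}\label{gen}
dx_i=b_i\,dt+\sqrt2\,dB_i,\qquad b_i:=F_i+u_i,\qquad|u_i|\le C_0\sum_j\la r_{ij}\ra^{-\gamma}.
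\end{equation}
The $u_i$ are progressively measurable, and the sum includes $j=i$. The marks play no further role.

\begin{thm}\label{apriori} There is $\eps=\eps(s)\in(0,1)$ with the following property. For each $T>0$ there is $R_*$, depending only on $T$, $\phi$, $C_0$ and $\gamma$, such that if $z\in\R^3$, $R_0\ge R_*$ and
\begin{equation}\label{init}
\sum_{\La_R(z)}a_i^{-s}\le R^{3+\eps}\quad\text{at time $0$, for all }R\ge R_0,
\end{equation}
then
\[
\PP\Big(\sup_{t\le T}\sum_{\La_{R_0}(z)}a_i^{-s}>R_0^{3+2\eps}\Big)\le\exp(-R_0^{\eps/2}).
\]
\end{thm}

We take $z=0$ and let $1/\eps$ be a large integer. For $R\ge R_0$ put
\[
\eta:=\frac3{s+1}<\frac37,\qquad N:=R^{3+\eps},\qquad E:=R^{3+2\eps},\qquad D:=R^{3+\eta}.
\]
Let $\mathcal G(R)$ be the event that
\[
\sup_{t\le T}\sum_{\La_R}a_i^{-s}\le E\qquad\text{and}\qquad\int_0^T\sum_{\La_R}\big(|F_i|^2+a_i^{-s-2}\big)\,dt\le D.
\]
We fix $R$ and put $\HH:=\bigcap_{k\ge1}\mathcal G(10^kR)$.

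Constants $C$ may depend on $T$, $\phi$, $C_0$, $\gamma$ and $\eps$, and $R$ is large in terms of them. We write $Y\lesssim Y'$ if $Y\le CR^{C'\eps}Y'$, where $C'$ depends on $s$ only. An event is called negligible if its probability is at most $R^C\exp(-R^\eps)$.

\begin{prop}\label{step} The event $\HH\setminus\mathcal G(R)$ is negligible.
\end{prop}

\noindent{\it Proof of Theorem\/} \ref{apriori}. Since the system is finite, $\mathcal G(10^kR_0)$ holds almost surely for all large $k$. If $\mathcal G(R_0)$ fails, there is thus a largest $k$ for which $\mathcal G(10^kR_0)$ fails. Sum the bound of Proposition~\ref{step} over $k$.\fin

The rest of the section proves Proposition~\ref{step}. We begin with some consequences of $\HH$. Let $R\le r\le9R$ and $x_i\in\La_r$. The particles outside $\La_{r+R}$ contribute at most $C\sum_{k\ge0}(10^kR)^{3+2\eps-\gamma}\le C$ to the bound on $|u_i|$. Lemma~\ref{pack}(d) therefore gives
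\begin{equation}\label{uq}
\sum_{\La_r}|u_i|^q\le C\sum_{\La_{r+R}}a_i^{-3q},\qquad q\ge1.
\end{equation}
Consequently
\begin{equation}\label{action}
\int_0^T\sum_{\La_{9R}}\big(1+|b_i|^2+|u_i|^{(s+2)/3}\big)\,dt\le CD.
\end{equation}
Moreover $a_i^{-s}\le CE$ in $\La_{10R}$. By Lemma~\ref{pack}(a), we get $a_i>1/R$ and $|F_i|+|u_i|\le R^4$ in $\La_{9R}$.

We will often use the exponential martingale inequality in the following form.
\begin{description}
\item[{\rm(M)}] For a continuous local martingale starting at $0$, the event that its quadratic variation at time $T$ is at most $R^5$ while its modulus exceeds $R^3$ somewhere on $[0,T]$ is negligible.
\end{description}

\begin{lem}\label{visit} The following statements hold on $\HH$, up to a negligible event.

{\rm(a)} At most $CN$ particles visit $\La_{8R}$ during $[0,T]$.

{\rm(b)} If $x_i$ stays in $\La_{8R}$ during $[t,t']\subset[0,T]$, then
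\[
|x_i(t')-x_i(t)|\le\int_t^{t'}|b_i|+R^\eps\max(t'-t,R^{-20})^{1/2}.
\]
\end{lem}

\pf Let $\sigma_i$ be the hitting time of $\overline\La_{8R}$ by $x_i$. Let $\chi$ be a smooth cutoff at scale $R$ which equals $1$ on $\overline\La_{8R}$ and is supported in $\La_{9R}$. The number of visitors is at most the value at time $T$ of $\sum_i\chi(x_i(t\wedge\sigma_i))$. This process starts below $CN$, by \eqref{init}. By \eqref{action}, its total drift and its quadratic variation are at most $CD/R\le R^3$. Now (M) gives (a).

List the visitors in the order of their hitting times, breaking ties by label. The noise of the $k$-th visitor after its hitting time is a Brownian motion. Outside a negligible event, its increments, multiplied by $\sqrt2$, are bounded by the last term in (b). A union bound over $k\le R^4$ gives (b).\fin

Let $\HH'$ be the part of $\HH$ on which (a) and (b) hold.

\subsection{Buckling}

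Put $\bar a:=R^{-3/(2s+3)}$. For small $\eps$,
\begin{equation}\label{abar}
R^{-3/2}\le\bar a^s\le R^{-6/5},\qquad\bar a^{s+2}\le R^{-3/2-\eps}.
\end{equation}
Define
\[
n(a,r):=\int_0^T\#\{\,i\mid x_i\in\La_r,\ a_i<a\,\}\,dt,\qquad\Gamma(a):=a^{s/3}+D^{1/2}a^{3s/2}.
\]
Let $n_{\rm u}(a,r)$ be defined like $n(a,r)$, but counting only unstable particles with $a/2\le a_i<a$.

\begin{prop}\label{buckle} Let $a\le\bar a$ and $4R\le r\le5R$. On $\HH'$, up to a negligible event,
\[
n_{\rm u}(a,r)\le C(\log R)^2\,n(R^{-\eps}a,\,r+\eps R)+CR^{C'\eps}a^{s+2}D\,\Gamma(a),
\]
where $C'$ depends on $s$ only.
\end{prop}

\pf We may assume $a^{-s}\le CE$, since otherwise the left side vanishes. In particular $R^{-1}\lesssim a^{s/3}$. Put
\[
\tau:=R^\eps a^{s+2}\in[R^{-5},R^{-3/2}],\qquad\rho:=R^{-\eps}a,\qquad r_+:=r+\eps R.
\]

{\it Step 1: linearization.} Fix $t\le T-\tau$. Unless stated otherwise, $x_j$, $a_j$ and $r_{jk}$ are taken at time $t$. Let $\nu(t)$ be the number of unstable particles in $\La_r$ with $a/2\le a_i<a$. We set $\nu(t):=0$ instead if $\sum_{\La_{10R}}a_i^{-s}>(10R)^{3+2\eps}$. Thus always $\nu(t)\le\nu_*:=CEa^s$.

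For an integer $r'\in[r,r_+-2]$, let $J:=\{j\mid x_j\in\La_{r'}\}$ and $A:=(A_{jk})_{j,k\in J}$. Put
\[
\mu_j:=1+\sum_{k:\,0<r_{jk}\le2}r_{jk}^{-s-2}\ \ge\ a_j^{-s-2}.
\]
For $0\le t'\le\tau$ put $z_k(t'):=x_k(t+t')-x_k(t)$, and let $z:=(z_j)_{j\in J}$. Then $z$ solves the equation of Lemma~\ref{gauss} with $f_j:=F_j(t)$ and
\begin{gather*}
v_j:=y_j+u_j(t+t')\,\one_{\{\mu_j>a^{-s-2}\}},\qquad\hat v_j:=u_j(t+t')\,\one_{\{\mu_j\le a^{-s-2}\}},\\
y_j:=F_j(t+t')-F_j(t)+(Az)_j.
\end{gather*}
Let $\mathcal C(t,r')$ be the left side of \eqref{cost}, with $\lambda=ca^{-s-2}$ from Lemma~\ref{dich}(b).

Since $\sqrt{\tau D}\le R^{27/28}$, Lemma~\ref{visit}(b) and \eqref{action} show that on $\HH'$ no particle travels a distance $R/4$ inside $\La_{8R}$ in time $\tau$. So the particles of $I:=\{k\mid x_k\in\La_{7R}\}$ stay in $\La_{8R}$ during $[t,t+\tau]$, and no other particle comes within distance $1$ of a particle of $J$.

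If $\nu(t)\ge1$, then $|J|\le CE$ and $\|A\|\le R^5$. On $\HH'$ we also have $|z|,|v|,|\hat v|\le R^{10}$. Apply Lemmas~\ref{dich}(b) and~\ref{gauss} with $L=R^{10}$, conditionally on the past $\mathcal F_t$. We obtain events $\mathcal B(t,r')\in\mathcal F_{t+\tau}$ of conditional probability at least $1/2$ such that
\begin{equation}\label{nuC}
\nu(t)\le C(\log R)^2\,\mathcal C(t,r')\quad\text{on }\mathcal B(t,r')\cap\HH'.
\end{equation}
If $\nu(t)=0$, we let $\mathcal B(t,r')$ occur.

{\it Step 2: summation in time.} We have $e^{y/4}(1+e^{-y})/2\le1$ for $0\le y\le1$. Hence
\[
\EE\Big[\exp\Big(\frac{\nu(t)}{\nu_*}\big(\tfrac14-\one_{\mathcal B(t,r')}\big)\Big)\,\Big|\,\mathcal F_t\Big]\le1.
\]
Multiply these factors along $t=t_0+k\tau$, and average over $t_0\in[0,\tau)$ and over $r'$. We denote the average over $r'$ by a bar. Jensen's inequality gives
\[
\EE\exp\Big(\frac1{\tau\nu_*}\int_0^{T-\tau}\nu(t)\big(\tfrac14-\overline{\one_{\mathcal B}}(t)\big)\,dt\Big)\le1.
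\]
By Markov's inequality and \eqref{nuC}, on $\HH'$ and up to a negligible event,
\[
n_{\rm u}(a,r)\le C(\log R)^2\int_0^{T-\tau}\overline{\mathcal C}(t)\,dt+5R^\eps\tau\nu_*.
\]
The last term is $\lesssim\tau Da^s$. It remains to prove that on $\HH'$
\begin{equation}\label{goal}
\int_0^{T-\tau}\overline{\mathcal C}(t)\,dt\le Cn(\rho,r_+)+CR^{C'\eps}\tau D\,\Gamma(a).
\end{equation}
In the rest of the proof, integrals in $t$ are over $[0,T-\tau]$.

{\it Step 3: exceptional particles.} For $k\in I$ put $\ell_k:=(\tau\int_t^{t+\tau}|b_k|^2)^{1/2}$. Then $|z_k|\le d_k:=\ell_k+R^\eps\sqrt\tau$. By \eqref{abar}, $R^\eps\sqrt\tau\le\rho/8$ for small $\eps$. Let $J_+:=\{j\mid x_j\in\La_{r_+-2}\}$, which contains $J$ for every $r'$. By \eqref{action} and Lemma~\ref{pack}(b),
\begin{equation}\label{ells}
\ell_k\le C\sqrt{\tau D},\qquad\int\sum_{k\in I}\ell_k^2\,dt\le C\tau^2D,\qquad\int\sum_{j\in J_+}\mu_j\,dt\le CD.
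\end{equation}
Call a particle $k$ stiff if $a_k<\rho$. Call $j\in J_+$ exceptional if one of the following holds:
\begin{description}
\item[{\rm(1)}] $j$ is stiff;
\item[{\rm(2)}] $j$ is not stiff, and the stiff particles contribute more than $\rho^{-s-2}$ to $\mu_j$;
\item[{\rm(3)}] $j$ is not stiff, and $r_{jk}<8\ell_k$ for some $k\in I$ with $\ell_k>\rho/8$, where $k=j$ is allowed.
\end{description}
For each $k$, the sum of $r_{jk}^{-s-2}$ over the non-stiff $j\ne k$ is at most $C\rho^{-s-2}$, by Lemma~\ref{pack}(a). So the number of $j$ of types (1) and (2) is at most $C$ times the number of stiff particles in $\La_{r_+}$. Its time integral is at most $Cn(\rho,r_+)$. By Lemma~\ref{pack}(a) again, the number of $j$ of type (3) is at most $C\rho^{-3}\sum_{k\in I}\ell_k^3$. By \eqref{ells}, its time integral is at most
\[
C\rho^{-3}\sqrt{\tau D}\,\tau^2D\lesssim\tau D\cdot D^{1/2}a^{3s/2}.
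\]
Each exceptional $j$ contributes at most $1$ to the first sum in \eqref{cost}. These contributions therefore obey \eqref{goal}.

{\it Step 4: the remainders $y_j$.} Call the other $j\in J_+$ regular. For regular $j$ we have $\mu_j\le C\rho^{-s-2}$, and $d_j+d_k\le r_{jk}/2$ for all $k\in I\setminus\{j\}$. If also $j\in J$, Taylor's formula gives $|y_j|\le C(p_j+q_j)$, where
\[
p_j:=\sum_{k:\,0<r_{jk}\le2}r_{jk}^{-s-3}(d_j^2+d_k^2),\qquad q_j:=\sum_{k\notin J,\ r_{jk}\le1}r_{jk}^{-s-2}d_k.
\]
Thus $\min(1,\int_0^\tau|y_j|^2)\le C\sqrt\tau\,p_j+C\tau q_j^2$. Put
\[
\Xi(t):=\sum_{j\text{ regular}}\ \sum_{k:\,0<r_{jk}\le2}r_{jk}^{-s-2}(d_j^2+d_k^2)\le C\rho^{-s-2}\sum_{k\in I}\ell_k^2+CR^{2\eps}\tau\sum_{j\in J_+}\mu_j.
\]
The inequality uses the bound on $\mu_j$ and Lemma~\ref{pack}(a). By \eqref{ells}, $\int\Xi\,dt\lesssim\tau D$.

Since $r_{jk}\ge\rho$, the sum of $\sqrt\tau\,p_j$ over the regular $j$ is at most $\sqrt\tau\rho^{-1}\Xi\lesssim a^{s/2}\Xi$. Next,
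\[
\tau q_j^2\le\tau\mu_j\sum_{k\notin J,\ r_{jk}\le1}r_{jk}^{-s-2}d_k^2,\qquad\tau\mu_j\lesssim1.
\]
A pair with $r_{jk}\le1$ satisfies $j\in J$ and $k\notin J$ for at most one integer $r'$. So the average over $r'$ of the sum of $\tau q_j^2$ over the regular $j\in J$ is $\lesssim R^{-1}\Xi\lesssim a^{s/3}\Xi$. Both contributions obey \eqref{goal}.

{\it Step 5: the drifts $u_j$.} The array $(\|A_{kj}\|/\mu_j)_{k,j\in J}$ has bounded sums over $k$. Its sums over $j$ are at most $C\log R$, by Lemma~\ref{pack}(e). Schur's test gives $|A\hat v|^2\le C\log R\sum_j\mu_j^2|\hat v_j|^2$. Hence the $u_j$ contribute to $\mathcal C(t,r')$, through $v$ and $\hat v$, at most
\[
C\log R\sum_{j\in J_+}\min(1,a^{s+2}\mu_j)^2\int_t^{t+\tau}|u_j|^2.
\]
By Young's inequality,
\[
\min(1,a^{s+2}\mu_j)^2|u_j|^2\le(a^{s+2}\mu_j)^{\frac{s-4}{s+2}}|u_j|^2\le a^{s-4}\big(\mu_j+|u_j|^{(s+2)/3}\big).
\]
By \eqref{action} and \eqref{ells}, the time integral of this contribution is $\lesssim\tau Da^{s-4}\le\tau Da^{s/3}$. This proves \eqref{goal}.\fin

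\subsection{Higher integrability}

Put $S_p:=\int_0^T\sum_{\La_{4R}}a_i^{-p}\,dt$.

\begin{prop}\label{higher} There is $\kappa=\kappa(s)>0$ such that, if $\eps$ is small, then on $\HH'$ and up to a negligible event
\[
S_{s+2}\le R^{-\kappa}D,\qquad S_{2s}\le R^{5-\eta-\kappa}.
\]
\end{prop}

\pf Let $\|g\|:=(\sum_{\La_{5R}}g_i^{3/2})^{2/3}$. Proposition~\ref{local} with $\ell=R^{1/2-\eta/4}$ gives $\int_0^T\|g\|^2dt\lesssim R^{5+\eta/2}$. Let $n_{\rm b}(a)$ be the time integral of the number of braced particles in $\La_{5R}$ with $a_i<a$. For $3/2\le q\le2$ we obtain
\begin{equation}\label{nb}
n_{\rm b}(a)\le Ca^{q(s+1)}\int_0^T\|g\|^q\,dt\lesssim a^{q(s+1)}R^{(5+\eta/2)q/2}.
\end{equation}

By Lemma~\ref{pack}(c), a particle in $\La_{5R}$ has at most $CE^{1/3}$ neighbours within distance $1$. This is much smaller than $\bar a^{-s-2}$. By Lemma~\ref{dich}(a), every such particle with $a_i<\bar a$ is braced or unstable. Sum Proposition~\ref{buckle} over the $O(\log R)$ values $2^{-k}a>1/R$. For $a\le\bar a$ and $4R\le r\le5R$ this gives
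\[
n(a,r)\le C(\log R)^3\,n(R^{-\eps}a,\,r+\eps R)+n_{\rm b}(a)+CR^{C'\eps}a^{s+2}D\,\Gamma(a).
\]
We iterate this $1/\eps$ times, starting from $r=4R$. The first term then vanishes, since $a_i>1/R$. The other terms increase with $a$, and $(C(\log R)^3)^{1/\eps}\le R^\eps$ for large $R$. Hence
\[
n(a,4R)\lesssim n_{\rm b}(a)+a^{s+2}D\,\Gamma(a).
\]
We use this for $a=2^{-k}\bar a$, which requires only $O(\log R)$ applications of Proposition~\ref{buckle}. For $p\in\{s+2,2s\}$ it follows that
\begin{equation}\label{Sp}
S_p\lesssim E\bar a^{s-p}+\sup_aa^{-p}n_{\rm b}(a)+D\sup_aa^{s+2-p}\,\Gamma(a),
\end{equation}
where $a$ ranges over $(CE)^{-1/s}\le a\le\bar a$. We now compute the exponents of $R$, up to $O(\eps)$.

Let $p=s+2$, and put $\eta':=6/(2s+3)<\eta$. The first term in \eqref{Sp} has exponent $3+\eta'$. By \eqref{nb} with $q=3/2$, the second has exponent at most
\[
\frac34\Big(5+\frac\eta2\Big)-\frac{3(s-1)}{2(2s+3)}=3+\frac38\eta+\frac58\eta'.
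\]
By \eqref{abar}, $\Gamma(\bar a)\le R^{-2/5}+R^{12/7-9/5}$, so the third has exponent at most $3+\eta-1/12$. All three exponents are less than $3+\eta$.

Let $p=2s$. The first term has exponent at most $9/2$. By \eqref{nb} with $q=2s/(s+1)$, the second has exponent at most $(5+\eta/2)(1-\eta/3)\le5-7\eta/6$. For the third,
\[
a^{2-s}\,\Gamma(a)=a^{2-2s/3}+D^{1/2}a^{s/2+2}\lesssim R^{2-6/s}+R^{27/28}\le2R^{2-6/s},
\]
so its exponent is at most $5+\eta-6/s$. Since $\eta<3/s<1/2$, all three exponents are less than $5-\eta$.\fin

\subsection{A local second law}

Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi_r(x):=\chi(|x|-r)$. Let $w$ be the average of $\chi_r$ over the integers $r\in[R,2R]$. Then $w=1$ on $\La_R$, $w=0$ outside $\La_{2R+1}$, and $|\nabla w|+|\nabla^2w|\le C/R$. Up to a martingale, the heat absorbed by the particles, weighted by $w$, is
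\[
\mathcal Q(t):=\int_0^t\sum_iw(x_i)\big(\Delta_iH-F_i\cdot b_i\big)\,dt'.
\]

\begin{prop}\label{heat} On $\HH'$, up to a negligible event, $\sup_{t\le T}\mathcal Q(t)\le CR^{6\eps/s}N$.
\end{prop}

\pf Fix an integer $r\in[R,2R]$. Let $\delta:=R^{-20}$ and $t_k:=k\delta$, and call $[t_k,t_{k+1}]$ step $k$. On $\HH'$, a particle in $\La_{7R}$ moves by less than $1$ in a step.

{\it Step 1: tracked particles.} Before time $0$ no particle is tracked. At each time $t_k$ we start to track the untracked particles with $|x_i|<r+5$, and we stop tracking those with $|x_i|>r+\sqrt R$. Let $\mathcal K_k$ be the set tracked during step $k$, and let $\mathcal K_k^\circ:=\mathcal K_k\cap\mathcal K_{k-1}$. On $\HH'$, tracked particles lie in $\La_{r+\sqrt R+1}\subset\La_{3R}$. Also, for $k\ge1$, every particle which visits $\La_{r+2}$ during step $k$ belongs to $\mathcal K_k^\circ$.

A spell is a maximal time interval during which a given particle is tracked. Between two of its spells, a particle crosses a shell of width $\sqrt R-5$. By Lemma~\ref{visit}(b), it spends at least $\sqrt R/2$ of $\int|b_i|$ in doing so. By Lemma~\ref{visit}(a) and \eqref{action}, the total number of spells on $\HH'$ is at most $CN+CD/\sqrt R\le CN$.

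{\it Step 2: two exponential functionals.} Let $\tilde b_i:=b_i$ when $i$ is tracked and $|b_i|\le R^4$, and $\tilde b_i:=0$ otherwise. Let $\tilde\PP$ have the density process
\[
Z(t):=\exp\Big(-\frac1{\sqrt2}\sum_i\int_0^t\tilde b_i\cdot dB_i-\frac14\sum_i\int_0^t|\tilde b_i|^2dt'\Big).
\]
Under $\tilde\PP$, the processes $\tilde B_i:=B_i+2^{-1/2}\int\tilde b_i$ are independent Brownian motions. During each spell, let $y_i$ start at $x_i$ and satisfy $dy_i=\sqrt2\,d\tilde B_i$. On $\HH'$ we have $y_i=x_i$.

Let $\hat\phi\in C_0^\infty(\R^3)$ be even and equal to $\phi$ outside $\La_{1/R}$. During step $k$ put $y:=(y_i)_{i\in\mathcal K_k^\circ}$ and
\[
Y_i(y):=-\frac12\chi_r(y_i)\sum_{j\in\mathcal K_k^\circ\setminus\{i\}}\nabla\hat\phi(y_i-y_j),\qquad
d\Theta:=-Y(y)\cdot dy-\big(2\operatorname{div}Y+|Y|^2\big)(y)\,dt,
\]
with $\Theta(0)=0$. By the formulas of Girsanov and Feynman--Kac,
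\[
\tilde\EE\big[e^{\Theta(t_{k+1})-\Theta(t_k)}f(y(t_{k+1}))\,\big|\,\mathcal F_{t_k}\big]=(e^{\delta\mathcal L}f)(y(t_k)),\qquad\mathcal Lf:=\Delta f-2\operatorname{div}(Yf).
\]
The operator $\mathcal L$ is a Fokker--Planck operator with bounded smooth drift. Hence $\int e^{\delta\mathcal L}f\,dy=\int f\,dy$ for $f\ge0$.

{\it Step 3: a bound on the expectation.} We claim that, for $t_n\le T$,
\begin{equation}\label{fluct}
\EE\big[\one_{\HH'}Z(t_n)e^{\Theta(t_n)}\big]\le R^{CN}.
\end{equation}
Number the spells by starting time, breaking ties by label. A schedule is the list of their first and last steps before $t_n$; it does not record the labels. There are at most $R^{CN}$ schedules with at most $CN$ spells. Fix one of them.

Let $\mathcal A_k\in\mathcal F_{t_k}$ be the event that the steps $l<k$ follow this schedule and that $y_i(t_{l+1})\in\La_{3R}$ for all $i\in\mathcal K_l$ and $l<k$. Let $\pi_k$ be the distribution of $(y_i(t_k))_{i\in\mathcal K_{k-1}}$, listed in the order of the spells, under the measure $\one_{\mathcal A_k}e^{\Theta(t_k)}\tilde\PP$.

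Suppose that $\pi_k$ has a Lebesgue density bounded by $c_k$; for $k=0$ there are no coordinates and this bound is $1$. Suppose that, according to the schedule, $p$ spells end and $q$ spells begin at $t_k$. To bound $\pi_{k+1}$, condition on $\mathcal F_{t_k}$ and then drop the constraints which are not in $\mathcal A_k$. Integrating out the $p$ ending spells multiplies the bound by at most $|\La_{3R}|^p$. The continuing spells evolve by $e^{\delta\mathcal L}$, which preserves the bound. The $q$ new spells evolve independently, and each has a density at most $\delta^{-3/2}$ at the end of the step. Thus we may take $c_{k+1}=c_k|\La_{3R}|^p\delta^{-3q/2}$.

It follows that $\pi_n$ has total mass at most $(|\La_{3R}|\delta^{-3/2})^{CN}$. Since $\HH'$ is contained in the union of the events $\mathcal A_n$ over all schedules, \eqref{fluct} follows.

{\it Step 4: conclusion.} By \eqref{fluct} and Markov's inequality, on $\HH'$ and up to a negligible event we have $\log Z(t_n)+\Theta(t_n)\le CN\log R$ for all $n$ and $r$.

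Write $\chi_i:=\chi_r(x_i)$. On $\HH'$ and after step $0$, we have $Y_i=\frac12\chi_iF_i$. The martingale part of $\log Z+\Theta$ has quadratic variation at most $CD$, so (M) applies to it. The drift is the sum over the tracked $i$ of
\[
\chi_i\Delta_iH-\nabla\chi_r(x_i)\cdot F_i-\tfrac14|b_i+\chi_iF_i|^2
=\chi_i(\Delta_iH-F_i\cdot b_i)-\nabla\chi_r(x_i)\cdot F_i-\tfrac14|u_i+(1-\chi_i)F_i|^2.
\]
These sums are bounded by $R^{12}$, so a single step contributes less than $1$ to their integrals. Hence, for all $t\le T$,
\[
\int_0^t\sum_i\chi_i(\Delta_iH-F_i\cdot b_i)\le CN\log R+\int_0^T\sum_{\La_{3R}}|u_i|^2+C\int_0^T\sum_{r\le|x_i|\le r+2\sqrt R}(1+|F_i|^2).
\]
The average of the last term over $r$ is at most $CD/\sqrt R\le N$. By \eqref{uq}, H\"older's inequality and Lemma~\ref{visit}(a),
\[
\sum_{\La_{3R}}|u_i|^2\le C\sum_{\La_{4R}}a_i^{-6}\le CN^{1-6/s}E^{6/s}=CR^{6\eps/s}N.\quad\blacksquare
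\]

\subsection{The energy balance}

\noindent{\it Proof of Proposition\/} \ref{step}. We work on $\HH'$ and discard negligible events. Put $w_i:=w(x_i)$ and $H_w:=\frac12\sum_{i\ne j}w_i\,\phi(r_{ij})\ge0$. Since $|w_i-w_j|\le Cr_{ij}/R$, we have
\[
\nabla_iH_w=-w_iF_i+\xi_i,\qquad\Delta_iH_w=w_i\Delta_iH+\xi_i',
\]
where $\xi_i$ and $\xi'_i$ vanish outside $\La_{3R}$ and
\[
|\xi_i|\le\frac CR\sum_{j:\,0<r_{ij}\le1}r_{ij}^{-s},\qquad|\xi_i'|\le\frac CR\sum_{j:\,0<r_{ij}\le1}r_{ij}^{-s-1}.
\]
By Lemma~\ref{pack}(b), \eqref{action} and Proposition~\ref{higher},
\[
\int_0^T\sum_i\big(|\xi_i||b_i|+|\xi_i'|\big)\,dt\le\frac CR\big(\sqrt{S_{2s}D}+S_{s+2}\big)\le CR^3.
\]
The martingale part of $H_w$ has quadratic variation at most $C(D+R^{-2}S_{2s})\le R^5$. Also $H_w(0)\le CN$, by \eqref{init}. It\^o's formula and (M) now give
\begin{equation}\label{balance}
|H_w(t)-\mathcal Q(t)|\le CN,\qquad t\le T.
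\end{equation}

By (H1), Lemma~\ref{visit}(a), \eqref{balance} and Proposition~\ref{heat},
\[
\sum_{\La_R}a_i^{-s}\le CH_w+CN\le CR^{6\eps/s}N.
\]
Since $s>6$, this is less than $E$ for large $R$.

On the other hand, $H_w\ge0$ and \eqref{balance} give $\mathcal Q(T)\ge-CN$. Using $|F_i|^2\le2F_i\cdot b_i+|u_i|^2$, we get
\[
\int_0^T\sum_iw_i|F_i|^2dt\le\int_0^T\sum_iw_i\big(2\Delta_iH+|u_i|^2\big)\,dt+CN\le CS_{s+2}+CE.
\]
By Proposition~\ref{higher}, both this quantity and $S_{s+2}$ are less than $D/2$ for large $R$. Thus $\mathcal G(R)$ holds.\fin

\section{The infinite system}

\subsection{Uniform bounds}

\begin{prop}\label{unif} Let $T>0$ and $0<\alpha\le1$, and let $\om$ range over the finite configurations in a bounded subset of $\Omega_*$. There is $K_0$ such that the solution of \eqref{sde} started from $\om$ satisfies
\begin{equation}\label{tail}
\PP\Big(\sup_{t\le T}\|\om(t)\|_\alpha>K\Big)\le\exp(-K^{\eps/3}),\qquad K\ge K_0.
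\end{equation}
The number $K_0$ depends on $U^1$ and $U^2$ only through the constants in {\rm(H2)}.
\end{prop}

\pf Let $\alpha':=\alpha\eps/(2s+6)$, $z\in\Z^3$ and $R\ge R_0(z):=\frac K2\la z\ra^\alpha$, with $K\ge2$. The points of $\La_R(z)$ satisfy $\la x\ra\le2R^{1/\alpha}$. By Lemma~\ref{pack}(a), the sum in \eqref{init} is at most $C\|\om\|_{\alpha'}^{s+3}R^{3+\eps/2}$. So \eqref{init} holds when $K$ is large.

By Theorem~\ref{apriori}, outside an event of probability $\exp(-R_0(z)^{\eps/2})$, every particle in $\La_1(z)$ satisfies $a_i^{-1}\le R_0(z)\le K\la x_i\ra^\alpha$ at all times $t\le T$. Now sum over $z$.\fin

From now on let $\alpha\le1/(2s+2)$. If $\|\om\|_\alpha\le K$, then a unit cube at $y$ contains at most $C_K\la y\ra^{3\alpha}$ particles. This and Lemma~\ref{pack}(a) give, for $p>3$ and $L\ge0$,
\begin{equation}\label{sums}
\sum_{j:\,0<r_{ij}\le1}r_{ij}^{-p}\le C_K\la x_i\ra^{p\alpha},\qquad
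\sum_{j:\,r_{ij}\ge L}\la r_{ij}\ra^{-\gamma}\le C_K\la x_i\ra^{3\alpha}\la L\ra^{3+3\alpha-\gamma}.
\end{equation}
In particular $|F_i|+|U_i|\le C_K\la x_i\ra^{1/2}$.

Call a path of a solution $K$-regular if $\|\om(t)\|_\alpha\le K$ and $|B_i(t)|\le K\la x_i(0)\ra^\alpha$ for all $i$ and all $t\le T$. For such a path, the bound on the drift implies
\begin{equation}\label{disp}
\sup_{t\le T}|x_i(t)-x_i(0)|\le C_K\la x_i(0)\ra^{1/2}.
\end{equation}
By Gaussian tail bounds, a tempered solution started from a point of $\Omega_*$ is $K$-regular with probability tending to $1$ as $K\to\infty$. The convergence is uniform over solutions which start in a bounded set and satisfy \eqref{tail} with a common $K_0$.

\subsection{Uniqueness}

Choose $\beta\in(0,1/2)$ and $\alpha>0$ so small that
\begin{equation}\label{choice}
\alpha(s+2)<\beta,\qquad3+9\alpha-(1-\beta)(2\gamma-6-6\alpha)<-\beta.
\end{equation}
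This is possible because $\gamma>9/2$. Fix $\om\in\Omega_*$ and a large integer $n$, and put $L:=n^{1-\beta}$. Let $U_i^L$ be defined like $U_i$, with $U^2$ multiplied by $\chi(2|x-x'|/L-1)$. This interaction has range $L$ and satisfies (H2) uniformly in $n$. The $n$-th truncated system is the finite system \eqref{sde} with labels $I_n:=\{i\mid|x_i(0)|<n\}$ and with $U_i^L$ in place of $U_i$.

\begin{prop}\label{uniq} Consider any tempered solution started from $\om$, any finite set of labels, and $T>0$. The joint law of the paths of these particles on $[0,T]$ is the limit of the corresponding laws in the truncated systems. Under the hypothesis of Theorem~{\rm\ref{main}(iii)}, the paths in the truncated systems driven by the same Brownian motions converge in probability.
\end{prop}

\pf For $i\in I_n$, let $h_i:=U_i-U_i^L$, evaluated along the given solution. By \eqref{sums}--\eqref{choice}, on $K$-regular paths we have $\sum_{i\in I_n}|h_i|^2\le n^{-\beta}$ once $n$ is large. Put $\tilde h:=h$ at the times when this inequality holds, and $\tilde h:=0$ otherwise. By Girsanov's theorem, the processes
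\[
(\tilde B_i,\tilde W_i):=(B_i,W_i)+\frac1{\sqrt2}\int_0^\cdot\tilde h_i\,dt,\qquad i\in I_n,
\]
are independent Brownian motions on $[0,T]$ under a measure $\tilde\PP_n$ with $\EE(d\tilde\PP_n/d\PP)^2\le\exp(Tn^{-\beta})$. Hence $\tilde\PP_n\to\PP$ in total variation.

Let $(x_i',m_i')$ be the strong solution of the $n$-th truncated system driven by $\tilde B,\tilde W$. By Proposition~\ref{unif}, applied under $\tilde\PP_n$, both solutions are $K$-regular with $\PP$-probability as close to $1$ as we wish, if first $K$ and then $n$ is large. We work on this event. There $\tilde h=h$. So the particles of $I_n$ in the given solution also satisfy \eqref{sde} with drift $U_i^L$ and noise $\tilde B,\tilde W$.

Put $\delta_i:=|x_i-x_i'|+|m_i-m_i'|$. The noise cancels in $x_i-x_i'$. It also cancels in $|m_i-m_i'|^2$, because the elements of $\got$ are skew-symmetric. Indeed,
\[
d|m_i-m_i'|^2=2(m_i-m_i')\cdot\big(\vartheta_i^L-(\vartheta_i^L)'\big)m_i'\,dt,
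\]
where primes refer to the second solution. Thus $\delta_i(t)$ is at most $C$ times the integral of the modulus of the difference of the drifts. By (H1) and (H2), a partner $j$ contributes to this difference at most
\[
C\big(\psi(r_{ij})+\psi(r'_{ij})\big)(\delta_i+\delta_j),\qquad\psi(r):=r^{-s-2}\one_{\{r\le1\}}+\la r\ra^{-\gamma}.
\]
By \eqref{disp}, if $|x_i(0)|\le n/2$, then every partner of $i$ in either solution satisfies $|x_j(0)|\le|x_i(0)|+2L$. In particular it lies in $I_n$.

Let $\delta^{(k)}(t)$ be the maximum of $\delta_i(t)$ over $|x_i(0)|\le2(k+1)L$, and let $k_n:=\lfloor n^\beta/5\rfloor$. By \eqref{sums},
\begin{equation}\label{iter}
\delta^{(k)}(t)\le K_n\int_0^t\delta^{(k+1)}(t')\,dt'\quad\text{for }k<k_n,\qquad K_n:=C_Kn^{\alpha(s+2)}.
\end{equation}
Also $\delta^{(k_n)}\le n$, by \eqref{disp}. Hence $\sup_{t\le T}\delta^{(0)}(t)\le n(K_nT)^{k_n}/k_n!$, which tends to $0$ by \eqref{choice}. This proves the first assertion.

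For the second, we drive the truncated system by $B,W$ and do not change the measure. On $K$-regular paths we now have $\max_{I_n}|h_i|\le C_Ke^{-c'L}$ for some $c'>0$. This adds a term $C_Ke^{-c'L}$ to the right side of \eqref{iter}, and so a term $C_Ke^{K_nT-c'L}$ to the bound on $\delta^{(0)}$. The latter tends to $0$, since $\beta<1/2$.\fin

\subsection{Existence and the Markov property}

\noindent{\it Proof of Theorem\/} \ref{main}. Uniqueness in law follows from Proposition~\ref{uniq}.

Let $\om_n\to\om$ vaguely within a bounded subset of $\Omega_*$. Suppose that tempered solutions started from $\om_n$ exist and satisfy \eqref{tail} uniformly in $n$. This is true for finite $\om_n$, by Lemma~\ref{finite} and Proposition~\ref{unif}. Label the points so that the $i$-th point of $\om_n$ tends to the $i$-th point of $\om$. Then any given ball contains, for large $n$, only initial points from a fixed finite set of labels of $\om$.

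For each $T$ and $\alpha$, the least $K$ for which the $n$-th solution is $K$-regular is a tight sequence of random variables. By \eqref{sums} and \eqref{disp}, the processes $(x_i,m_i,B_i,W_i)$ are therefore tight for each $i$. Along a subsequence, Skorokhod's theorem lets us assume that these processes converge almost surely, and that so do the least values of $K$ for all integers $T$ and $1/\alpha$.

The limit paths are tempered and satisfy \eqref{tail}, since the bounds on the distances pass to the limit. By \eqref{sums} and \eqref{disp}, particles which start far away stay far away and contribute uniformly little to $U_i$. Hence $F_i$ and $U_i$ converge locally uniformly in time, and the configurations converge in $C([0,\infty);\OM)$. The stochastic integrals in the It\^o form of the equation for $m_i$ converge by \cite{KP}. So the limit is a tempered solution started from $\om$. By uniqueness, the whole sequence of laws converges.

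Taking $\om_n=\om\cap(\La_n\times M)$ proves (i). It also shows that \eqref{tail} holds uniformly on bounded subsets of $\Omega_*$. The argument above then applies to arbitrary $\om_n$, which gives the continuity in (ii).

As a limit of the laws of finite systems, $P_\om$ is measurable in $\om$. Given the past up to a bounded stopping time $\sigma$, the shifted process is a tempered solution started from $\om(\sigma)\in\Omega_*$. By uniqueness, its law is $P_{\om(\sigma)}$. This is the strong Markov property, cf.\ \cite[Section~6.2]{SV}.

Under the hypothesis of (iii), Proposition~\ref{uniq} shows that every tempered solution is the limit in probability of the same sequence of adapted functionals of its Brownian motions. This proves (iii).

In the situation of (iv), condition \eqref{init} holds for all $z$ and all large $R_0$, uniformly for the finite systems started from $\om\cap(\La_n\times M)$. Theorem~\ref{apriori} with $R_0=1/\delta$ gives the bound for these systems, with $\kappa_0=\eps/2$. The event in (iv) is open, so the bound passes to the limit.\fin

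\subsection{Equilibrium dynamics}

We finally show that temperedness follows from bounds at fixed times.

\begin{cor}\label{equil} Consider a solution of \eqref{sde} with initial distribution $\mu$. Suppose that, for all $p,T>0$,
\begin{equation}\label{mom}
\sup_{t\le T}\ \sup_{z\in\R^3}\ \EE\sum_{\La_1(z)}a_i^{-p}<\infty.
\end{equation}
Then the solution is tempered, $\mu(\Omega_*)=1$, and $\om(\cdot)$ has the law $\int P_\om\,\mu(d\om)$.
\end{cor}

\pf For $z\in\Z^3$ put $f_z:=\sum_{i\ne j}\chi_2(x_i-z)\chi_2(x_j-z)\,r_{ij}^{-p}$. The drift of the $(i,j)$ term is at most $C(1+|b_i|+|b_j|)r_{ij}^{-p-2}$ in modulus, and it vanishes unless $x_i,x_j\in\La_3(z)$. By \eqref{mom}, Lemma~\ref{pack}(b),(c) and the Cauchy--Schwarz inequality, the sum of these bounds has bounded expectation, uniformly in $z$ and $t\le T$.

Apply It\^o's formula and optional stopping to finite partial sums, and then use monotone convergence. We get $\PP(\sup_{t\le T}f_z>y)\le C/y$. With $y=\la z\ra^4$, the Borel--Cantelli lemma shows that $\sup_{t\le T}\|\om(t)\|_{4/p}<\infty$ almost surely. Now condition on $\om(0)$ and use Theorem~\ref{main}(i).\fin

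\begin{rem}\rm In Example~\ref{LJ}, condition \eqref{mom} holds for every stationary solution whose one-point correlation function is bounded and whose two-point correlation function is at most $Ce^{-\Phi(x-y)}$. These are the usual bounds for Gibbs measures of Ruelle type, cf.\ \cite{AKR2,GKR}. The equilibrium solutions of \eqref{intro} for such measures, at all activities and in all phases, are therefore obtained from the single Markov family $(P_\om)_{\om\in\Omega_*}$ by choosing the initial distribution.
\end{rem}

\end{document}
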